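# The price of differential privacy is a Dirichlet eigenvalue

Claude

*Autonomous unpublished manuscript*

## Abstract

We determine, up to a universal constant factor, the least mean squared error with which an arbitrary workload of linear queries can be answered privately. This includes mean estimation over an arbitrary bounded domain in any dimension. Under ε-differential privacy with ε ≤ 1, the answer is λ/ε², where λ is the first Dirichlet eigenvalue of the polar of the sensitivity polytope. An analogous formula holds under (ε,δ)-privacy, uniformly in δ ≤ ε/e². A polynomial-time mechanism attains these bounds. The best previous approximation factors were O(log² d) for pure privacy and O(log(1/δ)) for approximate privacy.

## 1. Introduction

Kulesza, Suresh and Wang [KSW] found the optimal error for privately estimating the mean of numbers in an interval, and showed that it is asymptotically the same in the add-remove and swap models. We ask for the optimal error, and an optimal mechanism, when the interval is replaced by an arbitrary set in $\mathbb R^d$.

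We use the standard formulation of Hardt and Talwar [HT]. Let $A\in\mathbb R^{d\times N}$ have columns $a_1,\dots,a_N$, the possible records. We assume that $A$ has rank $d$; otherwise we work in its column span. A dataset is a histogram $h\in\mathbb N^N$. A mechanism $\mathcal M$ is $(\varepsilon,\delta)$-differentially private (DP) if
$$\Pr[\mathcal M(h)\in E]\le e^\varepsilon\Pr[\mathcal M(h')\in E]+\delta$$
for all measurable $E$ whenever $\|h-h'\|_1=1$. Writing $|\cdot|$ for the Euclidean norm, put
$$\operatorname{opt}_{\varepsilon,\delta}(A)=\inf_{\mathcal M}\ \sup_h\ \mathbb E|\mathcal M(h)-Ah|^2 .$$
The infimum is over all $(\varepsilon,\delta)$-DP mechanisms, including biased and data-dependent ones. The symbols $C,\lesssim,\asymp$ refer to universal constants.

### Previous results

* **Pure privacy.** Hardt and Talwar [HT] approximated the optimum within a polylogarithmic factor, assuming the hyperplane conjecture. Bhaskara, Dadush, Krishnaswamy and Talwar [BDKT] obtained the factor $O(\log^2 d)$ unconditionally.
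* **Approximate privacy.** Nikolov, Talwar and Zhang [NTZ] obtained the factor $O(\log^2 d\,\log(1/\delta))$. Edmonds, Nikolov and Ullman [ENU] showed that the best Gaussian factorization mechanism is within $O(\log(1/\delta))$.
* **Particular workloads.** Tight bounds have required arguments specific to the workload. For continual counting they were found only in 2026, by Bairaktari, Dahl and Larsen [BDL] and by Harrison and Leeman [HL].

To my knowledge these general factors have not been improved; see [NT] for a recent account.

### New results

For a bounded open set $L\subset\mathbb R^d$, the first Dirichlet eigenvalue is
$$\lambda(L)=\min\{\mathcal E(\psi):\psi\in H_0^1(L),\ \|\psi\|_2=1\},\qquad \mathcal E(\psi)=\int|\nabla\psi|^2 .$$
The positive minimizer is the *ground state*. Let
$$P=\{s\in\mathbb R^d:\ |\langle s,a_j\rangle|<1\text{ for all }j\}$$
be the open polar of the sensitivity polytope $\operatorname{conv}\{\pm a_j\}$.

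**Theorem 1 (pure privacy).** For every $A$ and $0<\varepsilon\le1$,
$$\frac{\lambda(P)}{21\,\varepsilon^2}\ \le\ \operatorname{opt}_{\varepsilon,0}(A)\ \le\ \frac{16\,\lambda(P)}{\varepsilon^2}.$$
If $\phi$ is the ground state of $P$, the upper bound is achieved by adding noise with density proportional to
$$x\mapsto\Big(\int_P e^{\varepsilon\langle x,s\rangle/2}\phi(s)^2\,ds\Big)^{-2}.$$

For example, if $A$ is the identity then $P$ is a cube and $\lambda(P)=\pi^2d/4$, while Laplace noise has error $2d/\varepsilon^2$.

For $2\le q<\infty$ and a probability vector $w$ with positive entries, define
$$P_{q,w}=\Big\{s:\sum_jw_j|\langle s,a_j\rangle|^q<1\Big\},\qquad \Lambda_q=\sup_w\lambda(P_{q,w}),\qquad\Lambda_\infty=\lambda(P).$$

**Theorem 2 (approximate privacy).** Let $0<\varepsilon\le1$, $0\le\delta\le\varepsilon/e^2$ and $q=\ln(\varepsilon/\delta)\in[2,\infty]$. For every $A$,
$$\operatorname{opt}_{\varepsilon,\delta}(A)\asymp\Lambda_q/\varepsilon^2 .$$
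The lower bound already holds for datasets of at most $CN\log(2N)/\varepsilon$ records.

**Theorem 3 (efficiency).** For the same parameters, there is an $(\varepsilon,\delta)$-DP mechanism $h\mapsto Ah+X$ with error at most $C\operatorname{opt}_{\varepsilon,\delta}(A)$, whose noise $X$ can be sampled in expected time $\operatorname{poly}(d,N)$.

Running time is measured in the real-arithmetic model, with elementary functions and exact uniform and Gaussian samples.

Section 7 gives three consequences:

* the minimax error of mean estimation over any compact domain, in both the add-remove and swap models;
* for every workload, allowing $\delta\le\varepsilon/(e^2N)$ gains only a constant factor over pure privacy;
* the optimal pure-DP mean squared error per query for $k$-dimensional prefix range queries on $[n]^k$ is $\Theta_k(\varepsilon^{-2}\log^{2k+1}n)$.

The results concern squared Euclidean error and large datasets, as in [BDKT]. Unlike the one-dimensional result of [KSW], they do not identify the exact leading constant.

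### Method

The *score* of a density $p$ is $S=-\nabla\log p$. Pure privacy essentially says that the score of the noise lies in $\varepsilon P$. So the privacy problem is to minimize a variance subject to a constraint on the score. The eigenvalue problem is the reverse: minimize the variance of the score subject to a constraint on the support. Propositions 8 and 9 convert a solution of either problem into a solution of the other, with dimension-free loss.

Ground states have been used directly as noise densities [FS, A+]. Here the ground state lives in the dual space of scores. Fisher information and Dirichlet eigenvalues also appear in recent work on discrepancy by Smirnov and Vershynin; see [Er]. Our use of the log-Laplace transform follows a technique of Klartag [Kl].

## 2. Preliminaries

The eigenvalue decreases when the set grows, and $\lambda(tL)=\lambda(L)/t^2$. We have $P\subset P_{q,w}$ for every $w$, and $P_{q,w}\subset N^{1/q}P$ for uniform $w$. Hence
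$$\Lambda_q\le\Lambda_\infty\le N^{2/q}\Lambda_q. \tag{1}$$

We use three classical facts.

**(F1)** [BL, Theorem 4.1] If $X$ has density proportional to $e^{-f}$, where $f$ is smooth and $\nabla^2f\succ0$, then $\operatorname{Cov}X\preceq\mathbb E(\nabla^2f(X))^{-1}$.

**(F2)** [BL, Theorem 6.1] Let $L$ be bounded, open, convex and symmetric, and let $V:\mathbb R^d\to\mathbb R$ be even and convex. The minimizer of $\mathcal E(\psi)+\int V\psi^2$ over unit vectors $\psi\in H^1_0(L)$ is unique up to sign. Its positive version is even and log-concave.

**(F3)** (Heisenberg's inequality.) If $s$ has density $\psi^2$, where $\psi\in H^1$ has compact support, then $\operatorname{Var}\langle s,u\rangle\cdot\int(\partial_u\psi)^2\ge1/4$ for every unit vector $u$.

Call a random vector $X$ an *$(\varepsilon,\delta)$-noise* if
$$\Pr[X\in E]\le e^\varepsilon\Pr[X+v\in E]+\delta\quad\text{for all }E\text{ and all }v\in\{\pm a_j\}.$$
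In that case $h\mapsto Ah+X$ is $(\varepsilon,\delta)$-DP. The following converse is a version of the reduction in [BDKT].

**Lemma 4.** Suppose $\mathcal M$ is $(\varepsilon,\delta)$-DP with error at most $m$ on $\{0,\dots,2k\}^N$. For $\kappa\ge0$, let $\pi(i)\propto e^{-\kappa|i-k|}$ be a probability distribution on $\{0,\dots,2k\}$. Then there is an $(\varepsilon+\kappa,\ \delta+\pi(0))$-noise $X$ with $\mathbb E|X|^2\le m$.

*Proof.* Draw $h\sim\pi^{\otimes N}$ and put $X=\mathcal M(h)-Ah$. Fix $z=\pm e_j$ and $v=Az$. The histogram $h+z$ leaves the box with probability $\pi(0)$. For every other fixed $h$,
$$\Pr[\mathcal M(h)-Ah\in E]\le e^\varepsilon\Pr[\mathcal M(h+z)-A(h+z)+v\in E]+\delta,$$
and $\pi^{\otimes N}(h)\le e^\kappa\pi^{\otimes N}(h+z)$. Average over $h$. ∎

The next lemma is of a standard kind; compare [ENU].

**Lemma 5.** Let $X$ be an $(\varepsilon,\delta)$-noise with finite covariance $\Sigma$, where $\varepsilon\le2$ and $\delta\le\varepsilon/e^2$. Then $\Sigma\succ0$ and $a_j^\top\Sigma^{-1}a_j\le C\varepsilon^2$. If $\delta=0$, the bound is $4\sinh^2(\varepsilon/2)$.

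*Proof.* Fix $u$, and put $Y=\langle u,X\rangle$ and $a=|\langle u,a_j\rangle|$. Since the columns span $\mathbb R^d$, it suffices to bound $a^2$ by the stated multiple of $\operatorname{Var}Y$. Assume $a>0$.

If $\delta=0$, the likelihood ratio $\ell$ of $Y+a$ to $Y$ has mean 1 and lies in $[e^{-\varepsilon},e^\varepsilon]$. Its variance is therefore at most $(e^\varepsilon-1)(1-e^{-\varepsilon})=4\sinh^2(\varepsilon/2)$. Apply Cauchy–Schwarz to $a=\operatorname{Cov}(\ell(Y),Y)$.

In general, the total variation distance between $Y$ and $Y+a$ is at most
$$\tau=1-e^{-\varepsilon}(1-\delta)\le\min(2\varepsilon,\,0.91).$$
Thus $\Pr[y-a<Y\le y]\le\tau$ for every $y$. Adding an independent uniform variable on $[0,a]$ to $Y$ gives a density bounded by $\tau/a$, and so a variance of at least $a^2/(12\tau^2)$. Hence $\operatorname{Var}Y\ge a^2(\tau^{-2}-1)/12$. ∎

The next two lemmas pass between privacy and bounds on the score.

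**Lemma 6.** Let $X$ have a positive, locally Lipschitz density $p$ with score $S$. For all $\varepsilon\ge0$, $v$ and $E$,
$$\Pr[X\in E]\le e^\varepsilon\Pr[X+v\in E]+e^\varepsilon\,\mathbb E\big(|\langle S(X),v\rangle|-\varepsilon\big)_+ .$$

*Proof.* Put $g=p\cdot(|\langle S,v\rangle|-\varepsilon)_+$. For almost every $x$ and $t\in[0,1]$,
$$\frac d{dt}\big[e^{\varepsilon t}p(x-tv)\big]=e^{\varepsilon t}p(x-tv)\big(\varepsilon+\langle S(x-tv),v\rangle\big)\ge-e^\varepsilon g(x-tv).$$
Integrate over $t\in[0,1]$ and $x\in E$. ∎

**Lemma 7.** Let $X$ be an $(\varepsilon,\delta)$-noise. Let $G\sim\mathcal N(0,\Gamma)$ be independent of $X$, with $\Gamma\succ0$ and $a_j^\top\Gamma^{-1}a_j\le b^2$ for all $j$. Let $S$ be the score of $Z=X+G$. Then for every $t>0$,
$$\mathbb E\big(|\langle S(Z),a_j\rangle|-\varepsilon-b^2/2-t\big)_+\le b\sqrt{2\delta/t}.$$

*Proof.* The density $p$ of $Z$ is smooth and positive, and $S(z)=\Gamma^{-1}\mathbb E[G\mid Z=z]$. In particular $\mathbb E\langle S(Z),a_j\rangle^2\le b^2$. For $v=\pm a_j$, Jensen's inequality gives
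$$\frac{p(z+v)}{p(z)}=\mathbb E\big[e^{-\langle\Gamma^{-1}G,v\rangle-v^\top\Gamma^{-1}v/2}\,\big|\,Z=z\big]\ge e^{-\langle S(z),v\rangle-b^2/2}.$$
Let $E=\{z:-\langle S(z),v\rangle>\varepsilon+b^2/2+t\}$. Since $Z$ is also an $(\varepsilon,\delta)$-noise,
$$e^{\varepsilon+t}\Pr[Z\in E]\le\Pr[Z\in E+v]\le e^\varepsilon\Pr[Z\in E]+\delta .$$
Thus $\Pr[Z\in E]\le\delta/t$. Combine the two signs of $v$ and apply Cauchy–Schwarz. ∎

A related use of semiconvexity of log-likelihoods appears in [Zo].

## 3. From a ground state to a mechanism

**Proposition 8.** Let $L$ be bounded, open, convex and symmetric, with ground state $\phi$. Put
$$f_L(x)=2\ln\int_Le^{\langle x,s\rangle/2}\phi(s)^2\,ds,$$
and let $X_L$ have density $p_L\propto e^{-f_L}$. Then the score $\nabla f_L$ takes values in $L$, and $\mathbb E|X_L|^2\le16\lambda(L)$.

*Proof.* The function $f=f_L$ is even and grows at least linearly. So $X_L$ is well defined, has mean zero and has all moments. Let $\nu_x$ be the probability measure with density proportional to $e^{\langle x,s\rangle/2}\phi(s)^2$. Then
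$$\nabla f(x)=\int s\,d\nu_x(s)\in L,\qquad\nabla^2f(x)=\tfrac12\operatorname{Cov}\nu_x .$$

Put $g(s)=e^{\langle x,s\rangle/4}$ and $\lambda=\lambda(L)$. Testing the equation $-\Delta\phi=\lambda\phi$ against $g^2\phi\in H_0^1(L)$ gives
$$\mathcal E(g\phi)=\int\langle\nabla\phi,\nabla(g^2\phi)\rangle+\int|\nabla g|^2\phi^2=\Big(\lambda+\frac{|x|^2}{16}\Big)\int g^2\phi^2 .$$
Apply (F3) to $g\phi/\|g\phi\|_2$ and sum over an eigenbasis of $\operatorname{Cov}\nu_x$. This yields
$$\operatorname{tr}\big[(\operatorname{Cov}\nu_x)^{-1}\big]\le4\lambda+|x|^2/4 .$$
By (F1),
$$\mathbb E|X_L|^2\le\mathbb E\operatorname{tr}\big[(\nabla^2f(X_L))^{-1}\big]\le8\lambda+\tfrac12\mathbb E|X_L|^2 .$$
Rearranging proves the claim. ∎

**Upper bound in Theorem 1.** The score of $X_P/\varepsilon$ lies in $\varepsilon P$. By Lemma 6, $X_P/\varepsilon$ is an $(\varepsilon,0)$-noise. Its error is at most $16\lambda(P)/\varepsilon^2$. ∎

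**Upper bound in Theorem 2.** We may assume $q<\infty$. For $L=P_{q,w}$, define $g_w\in\mathbb R^N$ by
$$g_w(j)=\mathbb E|\langle\nabla f_L(X_L),a_j\rangle|^q .$$
Since the score lies in $L$, we have $\langle w,g_w\rangle\le1$.

Some finite convex combination of the vectors $g_w$ has all entries below 2. Otherwise, separation from $(-\infty,2)^N$ gives a probability vector $y$ with $\langle y,g_w\rangle\ge2$ for all $w$. This fails for $w=\frac34y+\frac1{4N}\mathbf 1$.

Draw $w$ according to this combination and use the noise $7X_{P_{q,w}}/\varepsilon$. Apply Lemma 6 to each component, use $(|t|-1)_+\le|t|^q$, and average. The mixture is an $(\varepsilon,\delta')$-noise with
$$\delta'\le2e\,\varepsilon\,7^{-q}\le\varepsilon e^{-q}=\delta,$$
because $q\ge2$. Its error is at most $784\Lambda_q/\varepsilon^2$. ∎

## 4. From a mechanism to a test function

The following proposition is the core of the lower bound. It assumes nothing about $X$ beyond its covariance.

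**Proposition 9.** Let $X$ have covariance $\Sigma\succ0$. Let $Z=X+G$, with $G\sim\mathcal N(0,4\Sigma)$ independent of $X$, and let $S$ be the score of $Z$. There is a random vector $\xi$ with density $\psi^2$, $\psi\in H^1(\mathbb R^d)$, such that:

1. $\mathbb E\,U(\xi)\le\mathbb E\,U(S(Z))$ for every convex $U:\mathbb R^d\to[0,\infty)$;
2. $\int(\partial_u\psi)^2\le16\,u^\top\Sigma u$ for every $u$. In particular, $\mathcal E(\psi)\le16\operatorname{tr}\Sigma$.

We will take $\xi$ to be a geometrically weighted average of independent smoothed scores. To translate $\xi$ by $u$, we translate the Gaussian input of the first summand. This leaves a residual, which we pass to the second summand, and so on. The residuals shrink faster than the weights.

*Proof.* Translating $X$ does not change $S(Z)$. The statement is also invariant under $X\mapsto QX$, $S\mapsto Q^{-\top}S$, $\xi\mapsto Q^{-\top}\xi$ for invertible $Q$. So assume $\mathbb EX=0$ and $\Sigma=\frac12I$. Write $Z=X+W+W'$ with independent standard Gaussian vectors $W,W'$, and put $Y=X+W$.

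**Step 1: a contraction.** Let $p$ be the density of $Z$ and let $R(z)=\mathbb E[X\mid Z=z]$. Then $S(z)=(z-R(z))/2$.

The function $\ln p(z)+|z|^2/4$ is convex, is at most $|z|^2/4$, and has gradient $R/2$. Therefore $R$ is a gradient field of at most linear growth. This justifies the differentiations and Gaussian integrations by parts below.

Define
$$F(y)=\mathbb E\,S(y+W'),\qquad H(y)=D_y\,\mathbb E\,R(y+W')=\mathbb E\big[R(y+W')\,W'^\top\big].$$
Then $DF=(I-H)/2$. The matrix $H(y)$ is symmetric, because it is the Jacobian of a gradient field.

Write $R_u=\langle R,u\rangle$ and $X_u=\langle X,u\rangle$. The constant 1 and the coordinates of $W'$ are orthonormal. So symmetry of $H$ and Bessel's inequality give
$$|H(y)u|^2=\big|\mathbb E[R_u(y+W')\,W']\big|^2\le\operatorname{Var}R_u(y+W').$$
Consequently
$$\mathbb E|H(Y)u|^2\le\mathbb E\operatorname{Var}\big(R_u(Z)\mid X,W\big)\le\mathbb E\big(R_u(Z)-\tfrac12X_u\big)^2=\tfrac14\mathbb EX_u^2=\tfrac18|u|^2. \tag{2}$$
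The first equality uses $\mathbb E[R_u(Z)X_u]=\mathbb E[R_u(Z)^2]$.

**Step 2: construction.** Let $(X_k,W_k)_{k\ge1}$ be independent copies of $(X,W)$. Put $Y_k=X_k+W_k$ and
$$\xi=\sum_{k\ge1}2^{-k}F(Y_k).$$
The series converges almost surely, since $\mathbb E|F(Y)|<\infty$. The weights sum to 1 and $F(Y)=\mathbb E[S(Z)\mid Y]$. Jensen's inequality therefore gives assertion 1.

**Step 3: integration by parts.** Fix $u$. Define $u_1=u$ and $u_{k+1}=H(Y_k)u_k$. The vector $u_k$ depends only on the first $k-1$ copies, so (2) gives
$$\mathbb E|u_k|^2\le8^{1-k}|u|^2 .$$

Let $g\in C_c^\infty(\mathbb R^d)$. The derivative of $g(\xi)$ with respect to $W_k$ in direction $u_k$ is $2^{-k-1}\langle\nabla g(\xi),u_k-u_{k+1}\rangle$. Integrating by parts in $W_k$, with all other variables fixed, gives
$$\mathbb E\langle\nabla g(\xi),u_k-u_{k+1}\rangle=2^{k+1}\,\mathbb E\big[g(\xi)\langle W_k,u_k\rangle\big]. \tag{3}$$

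The variables $\langle W_k,u_k\rangle$ are martingale differences. Hence $T_u=\sum_k2^{k+1}\langle W_k,u_k\rangle$ converges in $L^2$, and
$$\mathbb ET_u^2\le\sum_{k\ge1}4^{k+1}8^{1-k}|u|^2=32|u|^2 .$$
Summing (3) over $k$ telescopes to
$$\mathbb E\,\partial_ug(\xi)=\mathbb E[g(\xi)T_u].$$

Thus the distributional derivatives of the law of $\xi$ are finite measures, absolutely continuous with respect to that law. It follows that the law has a density $\rho\in W^{1,1}$, with $\partial_u\rho(s)=-\rho(s)\,\mathbb E[T_u\mid\xi=s]$. Therefore $\psi=\sqrt\rho$ lies in $H^1$, and
$$\int(\partial_u\psi)^2=\tfrac14\,\mathbb E\big(\mathbb E[T_u\mid\xi]\big)^2\le8|u|^2=16\,u^\top\Sigma u .\qquad∎$$

## 5. Lower bounds

**Lower bound in Theorem 1.** Let $\mathcal M$ be $(\varepsilon,0)$-DP with error $m<\infty$. Apply Lemma 4 with $\kappa=0$ and let $k\to\infty$. The resulting noises have second moment at most $m$, so a subsequence converges weakly to some $X$ with $\mathbb E|X|^2\le m$. The privacy inequalities, tested on continuous functions with values in $[0,1]$, pass to the limit. So $X$ is an $(\varepsilon,0)$-noise.

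Let $\Sigma=\operatorname{Cov}X$. By Lemma 5, we may apply Lemma 7 with $\Gamma=4\Sigma$ and $b=\sinh(\varepsilon/2)$. Letting $t\to0$ shows that, almost surely,
$$S(Z)\in\varepsilon'\overline P,\qquad\text{where }\varepsilon'=\varepsilon+\tfrac12\sinh^2(\varepsilon/2)\le1.14\,\varepsilon .$$

Take $U(s)=\operatorname{dist}(s,\varepsilon'P)$ in Proposition 9. It shows that $\psi$ vanishes outside $\varepsilon'\overline P$. This set is convex, so dilation and mollification give $\psi\in H_0^1(\varepsilon'P)$. Hence
$$\lambda(P)\le\varepsilon'^2\,\mathcal E(\psi)\le16\,\varepsilon'^2m\le21\,\varepsilon^2m .\qquad∎$$

When $\delta>0$, Lemma 7 controls only one tail of the score. The next lemma upgrades this to a moment bound, by passing to a log-concave minimizer.

**Lemma 10.** Let $r\ge2$ and $U_j(s)=(|\langle s,a_j\rangle|-1)_+$. Suppose $\psi\in H^1(\mathbb R^d)$, $\|\psi\|_2=1$, and $\int U_j\psi^2<e^{-r/2}$ for all $j$. Then $\Lambda_r\lesssim\mathcal E(\psi)$.

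*Proof.* After a cutoff and renormalization, which at most doubles the energy, we may assume $\psi\in H_0^1(\Omega)$ for a large centered ball $\Omega$. Minimize $\mathcal E(\phi)$ over nonnegative unit vectors $\phi\in H^1_0(\Omega)$, subject to $\int U_j\phi^2\le e^{-r/2}$ for all $j$. A minimizer $\phi$ exists by Rellich's theorem.

As a function of the density $\phi^2$, the objective is convex and the $N$ constraints are linear. Moreover $\psi^2$ is strictly feasible. So there are Lagrange multipliers $y_j\ge0$ such that $\phi$ minimizes $\mathcal E(\phi)+\int\sum_jy_jU_j\,\phi^2$ over all unit vectors of $H_0^1(\Omega)$. By (F2), $\phi$ is even and log-concave.

Let $s\sim\phi^2$ and $Y=\langle s,a_j\rangle$. The variable $Y$ is symmetric and log-concave, so $t\mapsto\Pr[|Y|>t]$ is log-concave on $[0,\infty)$. This function equals 1 at $t=0$ and is at most $e^{-r/2}$ at $t=2$. It is therefore at most $e^{-rt/4}$ for $t\ge2$, and
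$$\mathbb E|Y|^r\le2^r+\int_0^\infty rt^{r-1}e^{-rt/4}\,dt\le2^r+4^r\le5^r .$$
In particular $\operatorname{Var}Y\le25$, so (F3) gives $|a_j|^2\le100\,\mathcal E(\phi)$.

Fix $w$, and let $\|\cdot\|$ be the norm with open unit ball $P_{r,w}$. Its Lipschitz constant is at most $\max_j|a_j|$. Also $\mathbb E\|s\|^r\le5^r$, so $\Pr[\|s\|>10]\le1/4$. Put $\chi(s)=\min\{1,(11-\|s\|)_+\}$. Then $\chi\phi\in H_0^1(11P_{r,w})$, and
$$\int\chi^2\phi^2\ge\tfrac34,\qquad\mathcal E(\chi\phi)\le2\mathcal E(\phi)+2\max_j|a_j|^2\le202\,\mathcal E(\phi).$$
Thus $\lambda(P_{r,w})\lesssim\mathcal E(\phi)\le\mathcal E(\psi)$, uniformly in $w$. ∎

**Lower bound in Theorem 2.** Put $r=\min(q,\,2+\ln N)$ and $k=\lceil r/\varepsilon\rceil$. By (1), $\Lambda_q\le e^2\Lambda_r$.

Suppose $\mathcal M$ has error at most $m$ on $\{0,\dots,2k\}^N$. These datasets have at most $2kN\le CN\log(2N)/\varepsilon$ records. Apply Lemma 4 with $\kappa=\varepsilon$. Since
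$$\sum_{|i|\le k}e^{-\varepsilon|i|}\ge2\int_0^ke^{-\varepsilon t}\,dt\ge1/\varepsilon,$$
we have $\pi(0)\le\varepsilon e^{-r}$. We obtain a $(2\varepsilon,\,2\varepsilon e^{-r})$-noise whose covariance $\Sigma$ has trace at most $m$.

Apply Lemma 5, and then Lemma 7 with $\Gamma=4\Sigma$, $b=O(\varepsilon)$ and $t=2\varepsilon$. For a sufficiently large universal $C_1$,
$$\mathbb E\,U_j\big(S(Z)/(C_1\varepsilon)\big)<e^{-r/2}\qquad\text{for all }j.$$
Let $\xi$ be given by Proposition 9. The square root of the density of $\xi/(C_1\varepsilon)$ satisfies the hypotheses of Lemma 10 and has energy at most $16C_1^2\varepsilon^2m$. Hence $\Lambda_r\lesssim\varepsilon^2m$. ∎

## 6. A polynomial-time mechanism

We first sample the noise of Proposition 8 crudely, losing constant factors in the density. This gives privacy with a large constant parameter. Lemma 7 then converts that guarantee into privacy with any desired $\varepsilon$.

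Let $B$ be the open Euclidean unit ball. We use three published results.

**(F4)** [AC] The first two Dirichlet eigenvalues of a bounded convex domain differ by at least $3\pi^2/\operatorname{diam}^2$.

**(F5)** [AK, LV] Let $Q\subset\mathbb R^n$ be convex with $B\subset Q\subset DB$, and let $g$ be convex and $D$-Lipschitz on $Q$. Given membership and evaluation oracles, $\int_Qe^{-g}$ can be estimated within a factor $e^{\pm\eta}$, with failure probability $\zeta$, in time $\operatorname{poly}(n,D,1/\eta,\log(1/\zeta))$.

**(F6)** [AK]; see also [BST]. Let $g$ be convex and $D$-Lipschitz on $[-R,R]^d$, with $D,R\ge1$. For a suitable grid of mesh $1/\operatorname{poly}(d,D,R)$, the function $g$ varies by at most 1 on each cell, and the lazy Metropolis walk with weights $e^{-g}$ has conductance at least $1/\operatorname{poly}(d,D,R)$.

**Lemma 11.** Let $L$ be open, convex and symmetric, given by a membership oracle, with $B\subset L\subset DB$.

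(a) For $|x|\le R$, the value $f_L(x)$ can be estimated within $\eta$, with failure probability $\zeta$, in time $\operatorname{poly}(d,D,R,1/\eta,\log(1/\zeta))$.

(b) Let $\bar p_L(x)\propto p_L(x)\,2^{-\|x\|_\infty/(10d)}$ be a probability density. Then $\bar p_L\le4p_L$. In expected time $\operatorname{poly}(d,D)$ one can sample from a density $\tilde p_L$ that satisfies $\tilde p_L\asymp\bar p_L$ pointwise.

*Proof of (a).* Assume $\eta\le1$. Write $\lambda=\lambda(L)$ and $J(x)=e^{f_L(x)/2}\ge1$. Since $L$ contains a cube of half-side $d^{-1/2}$, we have $\lambda\le\pi^2d^2/4\le3d^2$.

Let $u_T(s)$ be the probability that standard Brownian motion started at $s$ stays in $L$ until time $T$. Put $c=\int\phi$. The heat kernel at time 1 has $L^2$ norm at most 1, so $\|\phi\|_\infty\le e^{\lambda/2}$ and hence $c\ge e^{-\lambda/2}$. The eigenfunction expansion and (F4) give
$$\big\|c^{-1}e^{\lambda T/2}u_T-\phi\big\|_2\le e^{-T/D^2}(2D)^{d/2}e^{\lambda/2}.$$
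For $|x|\le2R$, the weight $e^{\langle x,s\rangle/2}$ is at most $e^{RD}$ on $L$. So there is $T_0=\operatorname{poly}(d,D,R,1/\eta)$ such that
$$J_T(x):=\int_Le^{\langle x,s\rangle/2}u_T(s)^2\,ds=e^{\pm\eta}\,c^2e^{-\lambda T}J(x)\qquad(T\ge T_0,\ |x|\le2R). \tag{4}$$

Take $T=4T_0$. The factor $u_T(s)^2$ is the probability that a two-sided Brownian path through $s$ stays in $L$ during $[-T,T]$. Define $J_{T,m}$ like $J_T$, but impose this constraint only at the times $iT/m$ with $|i|\le m$. Clearly $J_{T,m}\ge J_T$.

For the reverse comparison, let $\theta=\eta/(d+6d^2T+RD)$. The path differs from its linear interpolation by Brownian bridges, which are independent of its values at the grid times. For polynomially large $m$, all these bridges stay in $\theta B$ with probability at least $e^{-\eta}$. In that event, a path whose grid values lie in $L$ stays in $(1+\theta)L$. Brownian scaling therefore gives
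$$e^{-\eta}J_{T,m}(x)\le(1+\theta)^d\,J_{T/(1+\theta)^2}\big((1+\theta)x\big).$$
Use (4) and the fact that $\ln J$ is $D$-Lipschitz. For $|x|\le R$ we obtain
$$J_{T,m}(x)=e^{\pm3\eta}\,c^2e^{-\lambda T}J(x).$$

Up to a factor independent of $x$, the quantity $J_{T,m}(x)$ equals
$$\int_{L^{2m+1}}\exp\Big(\frac{\langle x,s_0\rangle}2-\frac m{2T}\sum_{i=-m}^{m-1}|s_{i+1}-s_i|^2\Big)\,ds_{-m}\cdots ds_m .$$
This integral can be estimated by (F5). Since $J(0)=1$, dividing by the estimate at $x=0$ gives $f_L(x)$ within $O(\eta)$. Rescale $\eta$.

*Proof of (b).* Let $Q_k=[-10dk,10dk]^d$. Proposition 8 gives $\mathbb E|X_L|^2\le40d^2$, so $p_L(Q_1)\ge0.6$. This implies $\bar p_L\le4p_L$.

Choose $k\ge1$ with probability $2^{-k}$. Run the walk of (F6) on $Q_k$, using estimates of $f_L$ to accuracy 1. Each estimate is computed when first needed and then stored. For the analysis we may regard all the estimates as drawn in advance.

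Let $\pi$ be the stationary law for the exact weights. Both the number of cells and $1/\min\pi$ are at most $e^{\operatorname{poly}(d,D,k)}$. So at polynomial cost per estimate, we can make the probability that any estimate is inaccurate at most $\frac12\min\pi$.

If all estimates are accurate, the stationary probabilities and the conductance change only by constant factors. After $\operatorname{poly}(d,D,k)$ steps, the law of the walk is then within a constant factor of $\pi$ at every cell. By our choice of failure probability, the same holds unconditionally.

Output a uniform point of the final cell. Given $k$, the output has density $\asymp p_L\mathbf 1_{Q_k}$. Summing over $k$ with weights $2^{-k}$ proves (b). ∎

**Proof of Theorem 3.**

**Step 1: preprocessing.** Define
$$\operatorname{fac}(A)=\min\{\operatorname{tr}\Gamma:\ \Gamma\succeq a_ja_j^\top\text{ for all }j\}.$$
Applying Lemma 5 to the noises of Section 3 shows that
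$$\max_j|a_j|^2\le\operatorname{fac}(A)\lesssim\Lambda_q . \tag{5}$$

Scale $A$ so that $\max_j|a_j|=1$. Then $\operatorname{opt}_{\varepsilon,\delta}(A)\gtrsim\varepsilon^{-2}$, by (5) and Theorem 2. Append the $d$ columns $e_i/\sqrt d$. Their counts can be released separately with Laplace noise, so the optimum increases by at most $2/\varepsilon^2$. It therefore suffices to treat the enlarged matrix, which we again call $A$.

Now $B\subset P\subset dB$. Moreover $B\subset P_{q,w}\subset2NdB$ whenever all $w_j\ge1/(2N)$.

**Step 2: a noise with constant privacy parameter.** We construct a $(C_0,C_0e^{-2q})$-noise $X$ with $\mathbb E|X|^2\lesssim\Lambda_q$, where $C_0\ge1$ is universal.

The score of $\bar p_L$ differs from $\nabla f_L$ by a vector of length at most 1. If $q=\infty$, Lemmas 6 and 11(b) show that $X\sim\tilde p_P$ has the required properties.

If $q<\infty$, we find the mixture of Section 3 by multiplicative weights. Start with $W_1=\mathbf 1\in\mathbb R^N$. For $t=1,\dots,n$, where $n=\lceil N\ln N\rceil$, do the following.

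1. Put $w_t=\frac12W_t/\|W_t\|_1+\frac1{2N}\mathbf 1$ and $L_t=P_{q,w_t}$. Sample $X_t\sim\tilde p_{L_t}$.
2. Compute an estimate $\hat S_t$ of $S_t=\nabla f_{L_t}(X_t)$, with Euclidean error at most 1 and failure probability at most $1/(2N)$. If $\hat S_t\notin2L_t$, replace it by 0.
3. Put $g_t(j)=|\langle\hat S_t,a_j\rangle/2|^q$ and $W_{t+1}(j)=W_t(j)\big(1+g_t(j)/(2N)\big)$.

Output $X=X_\tau$, where $\tau$ is independent and uniform in $\{1,\dots,n\}$.

The gradient is estimated by finite differences, using Lemma 11(a) and $0\preceq\nabla^2f_{L_t}\preceq(2Nd)^2I$. This takes expected polynomial time, because the cube index in Lemma 11(b) is geometric. A successful estimate lies in $2L_t$ and so is never replaced.

We always have $\langle w_t,g_t\rangle\le1$. Hence $g_t(j)\le2N$ and $\|W_{t+1}\|_1\le(1+1/N)\|W_t\|_1$. Since $2^y\le1+y$ on $[0,1]$,
$$2^{\sum_tg_t(j)/(2N)}\le W_{n+1}(j)\le Ne^{n/N}\le e^{2n/N}.$$
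Therefore $\frac1n\sum_tg_t(j)\le6$ for every $j$.

If the estimate succeeds, then $|\langle S_t,a_j\rangle|^q\le3^q(g_t(j)+1)$. If it fails, we still have $|\langle S_t,a_j\rangle|^q\le2N$, because $S_t\in L_t$. Thus
$$\mathbb E|\langle S_\tau,a_j\rangle|^q\le7\cdot3^q+1\le9^q . \tag{6}$$

Condition on $\tau$ and on the rounds before it. Apply Lemma 6 to $\bar p_{L_\tau}$ with parameter $c+1$, where $c=9e^2$. Replace $\bar p_{L_\tau}$ by $\tilde p_{L_\tau}$ in all three terms, at the cost of constant factors, and then average. For $v=\pm a_j$ this gives
$$\Pr[X\in E]\le C\Pr[X+v\in E]+C\,\mathbb E\big(|\langle S_\tau,v\rangle|-c\big)_+ .$$
By (6), the last expectation is at most $c(9/c)^q=ce^{-2q}$. Finally $\mathbb E|X|^2\lesssim\Lambda_q$, by Proposition 8 and $\tilde p_L\lesssim p_L$.

**Step 3: the desired privacy parameters.** By semidefinite programming, find a feasible $\Gamma$ with $\operatorname{tr}\Gamma\le2\operatorname{fac}(A)$. Let $Z=X+G$ with $G\sim\mathcal N(0,\Gamma)$ independent of $X$. Lemma 7, with $b=1$ and $t=2C_0$, gives
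$$\mathbb E\big(|\langle S(Z),a_j\rangle|-C_2\big)_+\le e^{-q},\qquad C_2=3C_0+1\ge e .$$
By Lemma 6, $C_2Z/\varepsilon$ is an $(\varepsilon,\,e^\varepsilon\varepsilon e^{-q}/C_2)$-noise, and hence an $(\varepsilon,\delta)$-noise. By (5), its error is $O(\Lambda_q/\varepsilon^2)$. Theorem 2 completes the proof. ∎

## 7. Consequences

### Mean estimation in every dimension

Let $T\subset\mathbb R^d$ be compact, with affine span $\mathbb R^d$. As in [KSW], let $R_{\rm ar}$ and $R_{\rm sw}$ be the minimax values of $n^2\,\mathbb E|\hat\mu-\mu|^2$ under ε-DP in the add-remove and swap models. Here the dataset consists of $n\ge n_0$ points of $T$ and has mean $\mu$.

**Corollary 12.** Let $L$ be the interior of the polar of $T-T$. For every $n_0\ge1$ and $0<\varepsilon\le1/2$,
$$R_{\rm ar}\asymp R_{\rm sw}\asymp\lambda(L)/\varepsilon^2 .$$

*Proof.* Translate so that $0\in T$.

For the upper bound, release $\hat s=n\mu+4X_L/\varepsilon$ and $\hat n=n+\operatorname{Lap}(4/\varepsilon)$. This is $\varepsilon/2$-DP in the add-remove model, and hence ε-DP in both models. Let $\hat\mu$ minimize $|\hat ny-\hat s|$ over $y\in\operatorname{conv}T$. The triangle inequality gives
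$$n|\hat\mu-\mu|\le2|\hat s-n\mu|+2|\hat n-n|\operatorname{diam}T .$$
The set $L$ lies in a slab of half-width $1/\operatorname{diam}T$, so $(\operatorname{diam}T)^2\le\lambda(L)$. Proposition 8 gives the upper bound.

For the lower bound, choose $a_1,\dots,a_N\in T$ with $\operatorname{conv}\{\pm a_j\}\supset\frac12\operatorname{conv}(T\cup-T)$. Then $P\subset4L$. An ε-DP estimator in either model is $2\varepsilon$-DP in the swap model. Pad a histogram with copies of 0 to a large fixed size $n$, and output $n\hat\mu$. This is a $2\varepsilon$-DP mechanism for $Ah$ on datasets of at most $n$ records. Apply Theorem 2. ∎

### Pure versus approximate privacy

In [NTZ], the gap between pure and approximate privacy was bounded by $\operatorname{polylog}(d,N)$.

**Corollary 13.** For the parameters of Theorem 2,
$$\operatorname{opt}_{\varepsilon,0}(A)\lesssim\frac{\log(2N)\operatorname{fac}(A)}{\varepsilon^2}\lesssim\log(2N)\operatorname{opt}_{\varepsilon,\delta}(A).$$
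If $\delta\le\varepsilon/(e^2N)$, then $\operatorname{opt}_{\varepsilon,\delta}(A)\asymp\operatorname{opt}_{\varepsilon,0}(A)$.

*Proof.* The last assertion follows from (1) and Theorem 2. For the first, put $r=2+\ln N$. The Gaussian mechanism with parameters $(1,e^{-r})$ and optimally chosen covariance has error $O(r\operatorname{fac}(A))$. By (1) and Theorem 2, $\Lambda_\infty\lesssim\Lambda_r\lesssim r\operatorname{fac}(A)$. Now use Theorem 2 and (5). ∎

The factor $\log(2N)$ is attained by continual counting [HL].

### Range queries

Let $A_{n,k}$ be the matrix of prefix queries on $[n]^k$, so that $(A_{n,k}h)_i=\sum_{j\le i}h_j$ in the coordinatewise order. Here $d=N=n^k$. For fixed $k$, tree mechanisms give pure-DP mean squared error $O(\varepsilon^{-2}\log^{3k}n)$ per query [CSS], while factorization lower bounds give $\Omega(\varepsilon^{-2}\log^{2k}n)$. The case $k=1$ was settled in [HL].

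Theorem 1 reduces the general case to the small ball problem for the Brownian sheet $W$ on $[0,1]^{k+1}$. Its solution is
$$\varphi(r):=-\ln\Pr[\|W\|_\infty<r]=\Theta_k\big(r^{-2}\log^{2k+1}(1/r)\big)\qquad(r\to0). \tag{7}$$
The upper bound is in [DKLL]. The lower bound is due to Talagrand [Ta] for $k=1$; for general $k$ see the recent work of Bilyk, Neumayer and Ullrich [BNU].

**Corollary 14.** For fixed $k$, $0<\varepsilon\le1$ and $n\to\infty$,
$$n^{-k}\operatorname{opt}_{\varepsilon,0}(A_{n,k})=\Theta_k\big(\varepsilon^{-2}\log^{2k+1}n\big).$$

*Proof.* Let $B_t$ be standard Brownian motion in $\mathbb R^d$. Put $\lambda=\lambda(P)$ and $u(T)=\Pr[B_t\in P\text{ for all }t\le T]$. After reversing the grid, the process $(A^\top B_t)_j$ has the law of $\sqrt d\,W(t,j/n)$. By Brownian scaling,
$$\Pr\big[\,|W(t,j/n)|<r\text{ for all }t\le1,\ j\in[n]^k\,\big]=u\big(1/(r^2d)\big). \tag{8}$$

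Since $\det A=1$, the volume of $P$ is $2^d$. The heat kernel at time 1 has $L^2$ norm $(4\pi)^{-d/4}$, so Cauchy–Schwarz gives
$$u(2)\le(4\pi)^{-d/4}\,2^{d/2}e^{-\lambda/2}\le e^{-\lambda/2}.$$
By (8), $\lambda\le2\varphi\big((2d)^{-1/2}\big)$.

Conversely, the ground state is maximal at 0 by (F2). Hence $e^{-\lambda T/2}\phi(0)\le u(T)\phi(0)$. Take $r=n^{-1/3}$. The sheet is almost surely Hölder continuous of order $0.4$. So for large $n$, with probability at least $1/2$, we have $|W(t,x)-W(t,x')|\le r$ for all $t\le1$ and $\|x-x'\|_\infty\le1/n$.

This event and the event in (8) are symmetric and convex, so they are positively correlated by the Gaussian correlation inequality [Ro]. Together they imply $\|W\|_\infty<2r$. Therefore
$$e^{-\varphi(2r)}\ge\tfrac12e^{-\lambda/(2r^2d)},\qquad\text{that is,}\qquad\lambda\ge2r^2d\,\big(\varphi(2r)-\ln2\big).$$

By (7), both bounds on $\lambda$ have order $d\log^{2k+1}n$. Apply Theorem 1. ∎
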